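\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\mc#1{\mathcal{#1}}
\def\mf#1{\mathfrak{#1}}
\def\tx#1{\mathrm{#1}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\<{\langle}
\def\>{\rangle}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gal{\mathrm{Gal}}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cnd}[thm]{Condition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\sc
Arthur's multiplicity formula for special unitary groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove Arthur's multiplicity formula for special unitary groups, with pairings normalized by rigid inner twists. We also establish the refined local Langlands correspondence and the character identities for Arthur packets of $p$-adic special unitary groups in $n$ variables, when $p$ or $n$ is odd.
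\end{abstract}

\section{Introduction}

Arthur's conjectures \cite{Art89} describe the discrete automorphic spectrum of a reductive group in terms of parameters, finite groups attached to them, and pairings between these groups and local packets. The pairings are determined by endoscopic character identities. Rigid inner twists \cite{KalRI}, \cite{KalGRI} supply the normalizations that make these identities, and the resulting multiplicity formula, precise for every group. Kaletha and Ta\"ibi \cite{KT} compared this formulation with the one based on isocrystals, and proved in general the product formula for transfer factors on which it rests.

The conjectures themselves are known for few families of groups. For quasi-split classical and unitary groups \cite{Art13}, \cite{Mok15} the finite groups are abelian. For $\SL_n$ \cite{LL79}, \cite{HS12} a tempered packet is a single orbit under the adjoint group. In this paper we treat special unitary groups, where neither simplification is available.

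Let $G$ be an inner form of the quasi-split special unitary group in $n$ variables attached to a quadratic extension $E/F$, and let $\wt G$ be the corresponding unitary group. Suppose first that $F$ is $p$-adic. An Arthur parameter for $G$ lifts to a parameter $\psi$ for $\wt G$. The relevant finite group $\mc S^+_\psi$ is an extension of the group $X_\psi$ of self-twists of $\psi$ by an abelian group that governs the packet of $\wt G$. Self-twists permute the summands of $\psi$, and $\mc S_\psi^+$ can be non-abelian already for $n=3$. The packet of $G$ should be obtained by restriction, so its structure is controlled by intertwining operators $\wt\pi\otimes\omega\to\wt\pi$. In general $\wt\pi$ is not generic and no Whittaker model normalizes these operators. The character identities predict a normalization, and predict that it is multiplicative.

For $s\in\mc S_\psi^+$ we expand the endoscopic transfer attached to $(\psi,s)$ as $\sum_\pi\<s,\pi\>\Theta_\pi$. Our local result, Theorem \ref{thm:local}, states that if $p$ is odd or $n$ is odd, then each function $\<-,\pi\>$ is the character of a representation of $\mc S^+_\psi$. If moreover $\psi$ is tempered, then $\pi\mapsto\<-,\pi\>$ is a bijection from the packet onto the set of irreducible characters with the central character prescribed by the rigid inner twist. This is the conjecture of \cite[\S5.4]{KalRI} for $G$. No tameness is assumed; in particular $p$ may divide $n$. The character identities obtained by explicit methods, as in \cite{FKS}, concern supercuspidal parameters and large $p$.

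Now let $F$ be a number field. Our global result, Theorem \ref{thm:global}, is the formula
\[ m_\psi(\pi)=\frac1{|\mc S_\psi|}\sum_{s\in\mc S_\psi}\epsilon_\psi(s)\prod_v\<s,\pi_v\> \]
for the multiplicity of $\pi$ in the part of the discrete spectrum of $G$ attached to a discrete Arthur parameter $\psi$. As in \cite{Art13}, the average is defined by means of automorphic representations of general linear groups, and no Langlands group is assumed. The formula holds for every $n$ and every inner form. When $G$ is quasi-split it describes the whole discrete spectrum.

The global formula is deduced from the trace formula of $\wt G$ twisted by a character of the determinant. Such trace formulas were used for $\SL_n$ by Hiraga and Saito \cite{HS12}, and for similitude groups by Xu \cite{Xu18}. The passage from stable multiplicities to inner forms follows Ta\"ibi \cite{Tai19}. The local theorem is then deduced from the positivity of global multiplicities, an idea taken from \cite{Art13}. The new ingredient is a way to apply this idea to non-abelian groups. Since $\mc S^+_\psi$ is metabelian, it is enough to test against linear characters of certain subgroups. We globalize $\psi$ together with the action of such a subgroup, and produce the desired linear character at auxiliary inert places where all the self-twists become trivial. This forces us to change the inner form at those places, so the product formula of \cite{KT} is needed even for quasi-split $G$.

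It is asked in \cite[\S4.4]{KT} whether an endoscopic group that has elements related to those of $G$ at every place has a related pair of rational elements. In \S\ref{sub:hasse} we show that this fails for a special unitary group in four variables. Thus the generality in which \cite{KT} proves the product formula is necessary.

Three points are left open. First, when $p=2$, $n$ is even, and $X_\psi$ contains $(\Z/2\Z)^2$, we prove that $\<-,\pi\>$ is a character only on the subgroups whose image in $X_\psi$ does not contain $(\Z/2\Z)^2$. Second, we prove nothing about the pairing at split places where $G$ is a non-split inner form of $\SL_n$; for these see \cite{HS12}. Third, for non-quasi-split $G$ we do not show that the discrete parameters exhaust the discrete spectrum.

We use the stabilization of the twisted trace formula \cite{MW16} and the classification for unitary groups \cite{Mok15}, \cite{KMSW}. The inputs that these works left open have been supplied by \cite{AGIKMS} and by Halleck-Dub\'e's proof of the weighted fundamental lemma \cite{HD26}. From \cite{KMSW} we take only results proved there, not those deferred to its sequels.

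\tableofcontents

\section{Parameters and transfer}

\subsection{Notation}

Let $F$ be a number field or a local field of characteristic zero. Let $E/F$ be a quadratic \'etale algebra, which is a field if $F$ is global. Let $\wt G^*$ be the quasi-split unitary group in $n$ variables, $G^*$ its derived subgroup, and $D=\wt G^*/G^*$. We fix a Whittaker datum $\mf w$ for $G^*$ and a rigid inner twist $(G,z)$, where $z\in Z^1(P^\tx{rig}\to\mc E^\tx{rig},Z(G^*)\to G^*)$. It determines an inner form $\wt G$ of $\wt G^*$. For local $F$ the class of $z$ gives a character $\zeta$ of the center $\mu_n$ of $\SL_n(\C)$.

A Hermitian space $V$ of dimension $n$ defines a pure inner twist $\tx U(V)$ of $\wt G^*$. When $F$ is local and $E$ is a field, we write $\tx{sgn}(V)\in\{\pm1\}$ for the Kottwitz invariant of this twist. If $F$ is moreover $p$-adic, every $\wt G$ is of this form.

Put $R=\C^n$. Then ${}^L\wt G=\GL(R)\rtimes W_F$, the torus $\wh D$ is the group of scalars, and ${}^LG={}^L\wt G/\wh D$. Let $\Xi=H^1(W_F,\wh D)$. An element $a\in\Xi$ defines a character $\omega_a$ of $\wt G$ that factors through $D$. We write $\avg$ for the average over a finite set.

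Assume that $E$ is a field, and fix $c\in W_F\smallsetminus W_E$. We represent each $a\in\Xi$ by its unique cocycle with $a(c)=1$. The restriction $\chi_a=a|_{W_E}$ is a conjugate self-dual character of sign $+1$. A finite subgroup $X\subset\Xi$ cuts out an abelian extension $L_X/E$ that is Galois over $F$. The elements of $\Gal(L_X/F)$ outside $\Gal(L_X/E)$ are involutions, which we call \emph{reflections}. We write $\tau^*$ for the conjugate dual of $\tau$. A representation of any dimension is called \emph{good} if it is conjugate self-dual of sign $(-1)^{n-1}$.

\subsection{Twisted endoscopic data} \label{sub:data}

For a cocycle $a\in Z^1(W_F,\wh D)$ and a semi-simple $s\in\GL(R)$ put
\[ \mc H(s,a)=\{g\in{}^L\wt G\mid sgs^{-1}=a(g)g\}. \]
Let $R_\lambda$ be the eigenspaces of $s$, and let $W_F$ act on $\wh D$ by $w\cdot\lambda=a(w)w(\lambda)$. An element of $\mc H(s,a)$ above $w$ conjugates $\GL(R_\lambda)$ to $\GL(R_{w\cdot\lambda})$. The group $\mc H(s,a)$ maps onto $W_F$ exactly when $\lambda\mapsto\dim R_\lambda$ is invariant. It is then an endoscopic datum for $(\wt G,\omega_a)$ in the sense of \cite{KS99}, and all data are of this form. Depending on conventions $\omega_a$ may have to be inverted here, which affects nothing below.

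The endoscopic group $\wt H$ has one factor for each orbit of eigenvalues. It is a Weil restriction of a general linear group if the stabilizer of $\lambda$ acts trivially on $E$, and of a unitary group otherwise. We fix an isomorphism ${}^L\wt H\cong\mc H(s,a)$. By Shapiro's lemma and \cite[Theorem 8.1]{GGP}, a local parameter with values in $\mc H(s,a)$ is given by its representations on one eigenspace from each orbit. The only condition is that those belonging to unitary factors be good.

The quotient $\mc H(s,a)/\wh D$ is an ordinary endoscopic datum for $G$, with group $H=\ker(\wt H\to D)$. If $s\in\SL(R)$ it is a refined datum, and \cite[\S5.3]{KalRI} provides a normalized transfer factor $\Delta[\mf w,z]$. This is the Whittaker normalized factor of $G^*$ multiplied by a term $\<\tx{inv}[z],s\>$. Since there is no twisting automorphism, the relative transfer factor for $\wt H\times\wt G$ restricts to that for $H\times G$; compare \cite[\S3]{Xu16}. We normalize the former by requiring it to extend $\Delta[\mf w,z]$.

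\begin{fct} \label{fct:product}
Let $F$ be global, and let the datum attached to $s\in\SL(R)$ have related elements at every place. The product of the normalized local factors for $\wt H\times\wt G$ is the canonical adelic factor.
\end{fct}
\begin{proof}
For $H\times G$ this is \cite[Proposition 4.4.1]{KalGRI} as extended in \cite[\S4.4]{KT}. For both pairs of groups the canonical factor is normalized by pairing the same obstruction, which lies in the cohomology of a maximal torus of $G^*$, with the image of $s$ in $\wh G$ \cite[\S7.3]{KS99}. So the canonical factor for $\wt H\times\wt G$ extends that for $H\times G$.
\end{proof}

\subsection{The local pairings} \label{sub:pairings}

In the rest of this section $F$ is local. A \emph{parameter} is an admissible homomorphism $\psi:L_F\times\SL_2(\C)\to{}^L\wt G$, not necessarily bounded. It is \emph{tempered} if it is bounded and trivial on $\SL_2(\C)$. Put $s_\psi=\psi(1,-1)$, and let $\phi_\psi$ be the associated Langlands parameter. Every parameter for $G$ lifts to $\wt G$, uniquely up to twisting by $\Xi$ \cite{Lab85}.

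Let $C_\psi$ be the centralizer of $\psi$ in $\GL(R)$. Let $S_\psi^+$ be the group of those $s\in\SL(R)$ for which $s\psi s^{-1}=a_s\psi$ with $a_s\in Z^1(W_F,\wh D)$. This is the preimage of the centralizer in $\wh G$ of the parameter of $G$. We put $\mc S^+_\psi=\pi_0(S^+_\psi)$. Taking the class of $a_s$ gives an exact sequence
\[ 1\to N_\psi\to S^+_\psi\to X_\psi\to1,\qquad N_\psi=\C^\times C_\psi\cap\SL(R), \]
where $X_\psi\subset\Xi$ is the stabilizer of the class of $\psi$. It is killed by $n$.

When $E$ is a field, $\psi$ is determined by the good representation $R$ of $L_E\times\SL_2(\C)$. The centralizer of $\psi(c)$ is the isometry group of the bilinear form that exhibits the duality. The group $C_\psi$ is a product of orthogonal groups, one for each good irreducible constituent, and of symplectic and general linear groups \cite[\S4]{GGP}. In particular $\pi_0(N_\psi)$ is abelian.

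For semi-simple $s\in S_\psi^+$ the parameter $\psi$ factors through $\mc H(s_\psi s,a_s)$. Let $S\Theta_\psi^{\wt H}$ be the resulting stable virtual character of $\wt H(F)$ \cite[Theorem 3.2.1]{Mok15}. Its formation commutes with parabolic induction, which defines it for unbounded $\psi$, and with twisting by characters. Its restriction to $H(F)$ is what we take as the stable character of $H$. With $e(G)$ the Kottwitz sign, define
\[ \wt\Theta_\psi(s)=e(G)\cdot\tx{Trans}\big(S\Theta^{\wt H}_\psi\big),\qquad \Theta_\psi(s)=\wt\Theta_\psi(s)|_{G(F)}. \]
These are functions on regular elements, and $\Theta_\psi(s)$ is $e(G)$ times the transfer of the stable character of $H$. By \cite{Art96} and \cite{She08} it is a finite linear combination of irreducible characters. We define the \emph{local pairing} by
\begin{equation} \label{eq:pairing}
\Theta_\psi(s)=\sum_\pi\<s,\pi\>\Theta_\pi .
\end{equation}
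Thus the character identities hold by definition, and the local conjecture becomes a statement about the functions $\<-,\pi\>$.

The following properties are immediate. The function $\wt\Theta_\psi(s)$ transforms under conjugation by $\wt G(F)$ through $\omega_{a_s}^{\pm1}$. For $y\in\mu_n$ we have $\wt\Theta_\psi(ys)=\zeta(y)\wt\Theta_\psi(s)$. As functions of $s$, $\wt\Theta_\psi$ is invariant under conjugation by $C_\psi$, and $\Theta_\psi$ under conjugation by $S^+_\psi$.

If $\wt G=\tx U(V)$ and $t\in C_\psi$, we define $\wt\Theta^V_\psi(t)$ in the same way, with the transfer factor normalized by the pure inner twist. We shall need the following case of the classification for unitary groups.

\begin{fct} \label{fct:unitary}
Let $F$ be $p$-adic, $E$ a field, and $\psi$ bounded and trivial on one of the two copies of $\SL_2(\C)$ in its source. There are distinct irreducible representations $\wt\pi_\epsilon$ of $\tx U(V)$, indexed by the characters $\epsilon$ of $\pi_0(C_\psi)$ with $\epsilon(-1)=\tx{sgn}(V)$, such that $\wt\Theta^V_\psi(t)=\sum_\epsilon\epsilon(t)\Theta_{\wt\pi_\epsilon}$. For tempered $\psi$ these packets partition the tempered dual.
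\end{fct}
This is \cite[Theorem 1.6.1]{KMSW} in the tempered case, and \cite[\S5]{LLS} and \cite[Theorem 5.4.1]{AGIKMS} in the other case.

\subsection{Descent and change of rigidification}

\begin{lem} \label{lem:descent}
\begin{enumerate}
\item Suppose that $\psi$ and $s$ lie in the $L$-group of a Levi subgroup $\wt M^*\subset\wt G^*$. If $\wt M^*$ does not transfer to $\wt G$, then $\wt\Theta_\psi(s)=0$. Otherwise $z$ can be taken in $\wt M^*\cap G^*$, and $\wt\Theta_\psi(s)$ is parabolically induced from its analogue for $\wt M$.
\item $\wt\Theta_\psi(s)$ depends only on the image of $s$ in $\mc S_\psi^+$.
\end{enumerate}
\end{lem}
\begin{proof}
The character $S\Theta^{\wt H}_\psi$ is induced from the corresponding Levi subgroup of $\wt H$, and transfer commutes with induction. The normalizations are compatible. For the Whittaker normalized factor this is the usual descent property (see \cite[\S1.1]{KMSW}), the term $\<\tx{inv}[z],s\>$ is computed in a maximal torus of the Levi subgroup, and the Kottwitz signs agree. This proves the first point.

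Let $T$ be a maximal torus of the centralizer of $s$ in $S^{+,\circ}_\psi\subset C_\psi$. Every semi-simple element of $sS^{+,\circ}_\psi$ is conjugate under $S^{+,\circ}_\psi$ to an element $st$ with $t\in T$. Apply the first point to the Levi subgroup centralizing $T$. Its endoscopic datum does not depend on $t$, and neither does $\<\tx{inv}[z],s_\psi st\>$, because $T$ is connected.
\end{proof}

\begin{lem} \label{lem:rig}
\begin{enumerate}
\item Multiplying $z$ by a cocycle with values in a finite central subgroup multiplies $\wt\Theta_\psi$ by a linear character of $\mc S^+_\psi$.
\item Let $E$ be a field and $\wt G=\tx U(V)$. There is an integer $k$ such that, for $y\in\C^\times$ and semi-simple $t\in C_\psi$ with $yt\in\SL(R)$, the transfer factor for $yt$ normalized by $z$ is $y^k$ times the factor for $t$ normalized by $V$. Hence $\wt\Theta_\psi(yt)=y^k\wt\Theta^V_\psi(t)$. Moreover $\zeta(y)=y^k$ on $\mu_n$ and $(-1)^k=\tx{sgn}(V)$.
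\end{enumerate}
\end{lem}
\begin{proof}
By \cite[\S6]{KalRIBG}, multiplying $z$ by $x$ multiplies the transfer factor for $s$ by the pairing of $x$ with the cocycle $a_s^{\pm1}$. This is a character of $s$ that is trivial on $s_\psi$, which gives the first point.

For the second, write $z=xz_V$, where $z_V$ is the pure inner twist and $x$ takes values in $Z(\wt G^*)$. The dual group of $\wt G^*/Z(G^*)$ is $\SL(R)\times\C^\times$, and $(yt,y^{-1})$ is a lift of $t$ to it. Pairing the identity $\tx{inv}[z]=x\cdot\tx{inv}[z_V]$ with this lift gives
\[ \<\tx{inv}[z],yt\>=\<x,y^{-1}\>\<\tx{inv}[z_V],t\>. \]
Here $y^{2n}=1$ and $\<x,y^{-1}\>$ is a character of $\mu_{2n}$, so it equals $y^k$ for some $k$. The last two assertions are the cases $t=1$ and $y=t=-1$.
\end{proof}

\subsection{The leading generic coefficient}

In this subsection $z=1$. Write a virtual character $\Theta$ in the basis of standard modules, and let $\tx{Wh}(\Theta)$ be the sum of the coefficients of those that are $\mf w$-generic. Whittaker normalized transfer of stable virtual characters preserves $\tx{Wh}$. This is proved in \cite{Var17} and \cite[Appendix D]{AGIKMS} for $p$-adic $F$, and in \cite{She08} for Archimedean $F$. For a Langlands parameter $\phi$, the character $S\Theta_\phi^{\wt H}$ is the sum of the standard modules of the packet, and exactly one of these is generic for a given Whittaker datum \cite{Mok15}, \cite{Var17}. So its transfer to $G$ has $\tx{Wh}=1$.

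\begin{lem} \label{lem:generic}
For every $\psi$ there is a function $\ell:\tx{Irr}(G(F))\to\{0,1\}$ such that $\sum_\pi\ell(\pi)\<s,\pi\>=1$ for all $s\in\mc S_\psi^+$.
\end{lem}
\begin{proof}
Define the \emph{norm} of a standard module, or of a Langlands parameter, to be the length of the real part of its exponent. Let $b$ be the norm of $\phi_\psi$. Put $\ell(\pi)=1$ if the standard module of $\pi$ is $\mf w$-generic and has norm $b$, put $\ell(\pi)=0$ otherwise, and extend $\ell$ linearly.

By \cite[\S8.2]{Mok15} (compare \cite[(2.2.12)]{Art13}), $S\Theta^{\wt H}_\psi$ is the sum of $S\Theta^{\wt H}_{\phi_\psi}$ and a combination of characters $S\Theta^{\wt H}_\phi$ of smaller norm. Transfer preserves temperedness and commutes with induction, so it sends $S\Theta^{\wt H}_\phi$ to a combination of standard modules with the norm of $\phi$. The constituents of a standard module other than its Langlands quotient have smaller norm \cite{BW}. Hence $\ell$ kills all terms but the first, and agrees with $\tx{Wh}$ on the first.
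\end{proof}

Let $X\subset\Xi$ be a finite subgroup. We call a family $(\Theta_a)_{a\in X}$ of distributions on $\wt G(F)$ \emph{effective} if there are a representation $W$ of finite length and isomorphisms $A_a:W\otimes\omega_a\to W$ with
\[ A_aA_{a'}=A_{aa'},\qquad \Theta_a(f)=\tx{tr}(fA_a\mid W). \]
We use this term for any $z$, and also for Levi subgroups. Effectivity is preserved by exterior tensor products, by parabolic induction, and by multiplication with a character of $X$.

\begin{cor} \label{cor:gl}
Let $E$ be split and $z=1$. Then $\wt\Theta_\psi(s)$ depends only on the image of $s$ in $X_\psi$, and the resulting family is effective. The same holds for Weil restrictions of general linear groups.
\end{cor}
\begin{proof}
Here $N_\psi=\mu_nN_\psi^\circ$ and $\zeta=1$, which gives the first claim. By Lemma \ref{lem:descent} we may assume that $\psi$ is bounded and that the datum is elliptic. Let $\wt\pi$ be the unitary representation with parameter $\phi_\psi$. By local automorphic induction for unitary representations \cite{HH95}, \cite{FL25}, $\wt\Theta_\psi(s)$ is a multiple of the twisted character of $\wt\pi$. Normalize $A_a$ so that it preserves the Whittaker functional on the standard module of $\wt\pi$. These operators are multiplicative, and $\ell$ takes the value $1$ on their twisted characters. By Lemma \ref{lem:generic} the multiple is $1$. The argument is the same for Weil restrictions.
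\end{proof}

\section{The global multiplicity formula}

In this section $F$ is a number field.

\subsection{Global parameters}

A \emph{discrete parameter} is a formal sum $\psi=\boxplus_{i\in I}\psi_i$ of total dimension $n$, with distinct good summands $\psi_i=\sigma_i\boxtimes[b_i]$. Here $[b]$ is the $b$-dimensional irreducible representation of $\SL_2(\C)$, and $\sigma_i$ is a conjugate self-dual cuspidal representation of a general linear group over $E$. The sign of $\psi_i$ is $(-1)^{b_i-1}$ times the sign of $\sigma_i$, which is that of the Asai $L$-function with a pole at $1$. There are localizations $\psi_v$ \cite[\S2.4]{Mok15}. The group $\Xi$ acts on discrete parameters by twisting, and we write $X_\psi$ for the finite stabilizer of $\psi$.

We recall automorphic induction $\tx{AI}$ along a cyclic extension $L/E$ \cite{AC89}, \cite{Hen12}. Like base change, it is compatible with the local Langlands correspondence at all places. For cuspidal $\sigma$ over $L$, $\tx{AI}(\sigma)$ is the multiplicity-free sum of an orbit of cuspidal representations under twisting by the characters of $\Gal(L/E)$. This gives a bijection between Galois orbits over $L$ and twisting orbits over $E$. The size of the twisting orbit is the order of the stabilizer of $\sigma$. For abelian extensions we induce in cyclic steps.

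If $L=L_X$, Mackey's formula applied to Satake parameters gives
\begin{equation} \label{eq:asai}
L^S(x,\tx{AI}(\sigma),\tx{As}^\pm_{E/F})=\prod_rL^S(x,\sigma,\tx{As}^\pm_{L/L^r}),
\end{equation}
where $r$ runs over the reflections. No factor on the right vanishes at $x=1$ \cite{Sha81}.

Let $a\in X_\psi$ have order $d$, and put $L=L_{\<a\>}$. The datum $\mc H(s,a)$ is elliptic exactly when all factors of $\wt H$ are unitary, that is, when $s^{2d}=1$. The group $\Gal(L/E)$ acts freely on $\mu_{2d}$ with two orbits. Each $\lambda\in\mu_{2d}$ is fixed by one reflection $r_\lambda$, and each reflection fixes exactly two elements $\pm\lambda$. An elliptic datum together with a global parameter for $\wt H$ is therefore a $\Gal(L/E)$-equivariant family $e=(\tau_\lambda)_{\lambda\in\mu_{2d}}$ of formal sums over $L$, with $\tau_\lambda$ good with respect to $r_\lambda$. Its transfer is the sum of the $\tx{AI}(\tau_\lambda)$ over representatives of the two orbits. Let $\mc P_\psi(a)$ be the set of those $e$ whose transfer is $\psi$.

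\begin{lem} \label{lem:count}
Let $q$ be the number of orbits of $a$ on $I$. The set $\mc P_\psi(a)$ has $2^q$ elements. Each is a discrete parameter of its group $\wt H$, with $q$ summands in total. An equivariant family of conjugate self-dual $\tau_\lambda$ with transfer $\psi$ is automatically good.
\end{lem}
\begin{proof}
Let $P$ be an orbit, of size $k$. The sum $\psi_P$ of its members is the induction of a simple term $\tau$, unique up to Galois conjugation, whose stabilizer has order $k$. Since $\psi$ is multiplicity-free, a family with transfer $\psi$ contains exactly one Galois orbit of pairs $(\lambda,\tau')$ with $\tau'$ a summand of $\tau_\lambda$ lying over $P$. Conjugate duality preserves $P$, so $\tau'$ is conjugate self-dual with respect to $r_\lambda$. The Asai $L$-function of the wrong sign for the cuspidal terms of $\psi_P$ is regular at $1$. So by \eqref{eq:asai} any such $\tau'$ is good.

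It remains to count the pairs. There are $d/k$ choices of $\tau'$. Each is conjugate self-dual for exactly $k$ reflections, because $\psi_P$ is conjugate self-dual. Each reflection fixes two $\lambda$. This gives $2d$ pairs, and so two Galois orbits for each $P$.
\end{proof}

Let $e\in\mc P_\psi(a)$. Rescale the element $s$ of its datum into $\SL(R)$. The localization of $e$ is a parameter with values in $\mc H(s,a)$ that is conjugate to $\psi_v$. Thus $s$ defines $s_v\in S^+_{\psi_v}$, up to conjugation by $C_{\psi_v}$. For an irreducible admissible representation $\pi$ of $G(\A)$ put
\[ \<e,\pi\>=\prod_v\<s_v,\pi_v\>. \]
By the fundamental lemma, almost every factor is $1$ or $0$, according to whether or not $\pi_v$ has the Satake parameter given by $\psi_v$. By Fact \ref{fct:product} the product is independent of the rescaling, of $z$, and of $\mf w$.

Let $\wh{\mf g}_1$ be the weight $1$ space of the torus of Arthur's $\SL_2(\C)$ in $\mf{gl}(R)$. It carries commuting adjoint actions of $L_{F_v}$ and $s_v$. Put
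\begin{equation} \label{eq:sign}
\epsilon_\psi(e)=\prod_v\varepsilon\big(\tfrac12,\wh{\mf g}_1^{\,s_v=-1}\big).
\end{equation}

\subsection{The twisted trace formula}

Let $\mc A(\wt G)$ and $\mc A(G)$ be the spaces of square-integrable automorphic forms. Let $\mc A_\psi(\wt G)$ be the sum of the constituents of $\mc A(\wt G)$ whose Satake parameters are almost everywhere those of $\psi$. For $a\in X_\psi$, multiplication by $\omega_a$ preserves this space.

\begin{pro} \label{pro:ttf}
For $a\in X_\psi$ and $f=\prod f_v$ we have
\[ \tx{tr}\big(f\omega_a\mid\mc A_\psi(\wt G)\big)=\avg_{e\in\mc P_\psi(a)}\epsilon_\psi(e)\prod_v\wt\Theta_{\psi_v}(s_v)(f_v). \]
\end{pro}
\begin{proof}
The stabilization \cite[X.8.1]{MW16} states that
\[ I_\tx{disc}(\omega_a,f)=\sum_{\wt H}\frac{\tau(\wt G)}{\tau(\wt H)\,|\tx{Out}(\wt H)|}S^{\wt H}_\tx{disc}(f^{\wt H}). \]
The sum is over equivalence classes of elliptic data, $\tau$ is the Tamagawa number, and $\tx{Out}(\wt H)$ is the group of outer automorphisms of the datum. By the fundamental lemma for spherical functions \cite{LMW}, the identity holds separately for the near equivalence class of $\psi$.

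The discrete spectra of the Levi subgroups of $\wt G$ have weak transfers to general linear groups \cite[\S3.3]{KMSW}, \cite{Bad08}. So a term of $I_\tx{disc}$ coming from a proper Levi subgroup belongs to a formal sum $\tau\boxplus\tau^*\boxplus\cdots$. By the Jacquet--Shalika theorem this sum cannot be nearly equivalent to $\psi$. The left side is thus the trace in the proposition.

With $a$ normalized, $s$ and $s'$ give equivalent data exactly when $s'$ is conjugate to $\pm s$. The group $\tx{Out}(\wt H)$ has order $2$ if $s$ is conjugate to $-s$, and is trivial otherwise. We have $\tau(\wt G)=2$ and $\tau(\wt H)=2^h$, where $h$ is the number of factors of $\wt H$. So the right side is a sum over conjugacy classes of $s$ with coefficients $2^{-h}$.

By the stable multiplicity formula \cite[Theorem 5.1.2]{Mok15} and Lemma \ref{lem:count}, the terms belonging to $\psi$ are indexed by $\mc P_\psi(a)$. Each is $2^{h-q}$ times a product of local stable characters, times the value at $s_\psi$ of Arthur's sign character for $\wt H$. Since $s_\psi$ acts on $[b]$ by $(-1)^{b-1}$, that value is the global root number of the weight $1$ space in the dual Lie algebra of $\wt H$. The total coefficient is $2^{-q}=|\mc P_\psi(a)|^{-1}$.

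Finally we reindex by the involution of $\mc P_\psi(a)$ that moves the summands with even $b$ from $\tau_\lambda$ to $\tau_{-\lambda}$. It replaces $s_v$ by $s_\psi s_v$, and the fixed space of $s_\psi s_v$ in $\wh{\mf g}_1$ is the space in \eqref{eq:sign}. The proposition follows from Fact \ref{fct:product} and $\prod_ve(G_v)=1$.
\end{proof}

Let $S$ be a large finite set of places, and $\wt K^S$ the product of the hyperspecial subgroups outside $S$. The case $a=1$ and the linear independence of characters show that $\mc A_\psi(\wt G)^{\wt K^S}$ has finite length over $\wt G(F_S)$. They also show that the spherical Hecke algebra outside $S$ acts on it by the character attached to $\psi$.

\subsection{Restriction of automorphic forms}

The following lemma is a variant of the results of \cite[\S4]{HS12}.

\begin{lem} \label{lem:res}
Restriction of functions identifies $\mc A(G)$ with the space of $\Xi$-coinvariants of $\mc A(\wt G)$.
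\end{lem}
\begin{proof}
Let $\wt K\subset\wt G(\A_f)$ be compact open and let $K=\wt K\cap G(\A_f)$. Consider
\[ \det:\wt G(F)\backslash\wt G(\A)/\wt K\to B:=D(F)\backslash D(\A)/\det\wt K. \]
The target is a compact abelian Lie group. The Hasse principle for $G$ gives $D(F)\cap\det\wt G(\A)=\det\wt G(F)$. We also have $D(F)\cap\det\wt K=1$, as one sees at an Archimedean place. So the fiber over $1$ is $Y=G(F)\backslash G(\A)/K$.

Let $Z$ be the center of $\wt G$, and $T$ the identity component of $Z(F)\backslash Z(\A)/(Z(\A_f)\cap\wt K)$. Then $T\to B^\circ$ is an isogeny of compact tori. Let $\Lambda$ be its kernel. The preimage of $B^\circ$ is $Y\times^\Lambda T$, and the space of forms on it is $(\mc A(G)^K\otimes\C[\wh T])^\Lambda$, where $\wh T$ is the character group. Taking coinvariants under the characters of $B$ is taking the fiber of a $\C[\wh B]$-module at $1\in B$. This fiber is $(\mc A(G)^K\otimes\C[\wh\Lambda])^\Lambda=\mc A(G)^K$. Now pass to the limit over $\wt K$.
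\end{proof}

\subsection{The multiplicity formula}

Let $\mc A_\psi(G)$ be the image of $\mc A_\psi(\wt G)$ under restriction. It depends only on the $\Xi$-orbit of $\psi$.

\begin{thm} \label{thm:global}
Let $G$ be any inner form of $G^*$. The spaces $\mc A_\psi(G)$ attached to distinct $\Xi$-orbits of discrete parameters are linearly independent. If $G$ is quasi-split, their sum is $\mc A(G)$. The multiplicity in $\mc A_\psi(G)$ of an irreducible admissible representation $\pi$ of $G(\A)$ is
\[ m_\psi(\pi)=\avg_{a\in X_\psi}\ \avg_{e\in\mc P_\psi(a)}\epsilon_\psi(e)\<e,\pi\>. \]
\end{thm}
\begin{proof}
The space $\mc A(\wt G)$ is the direct sum of its near equivalence classes, and these are permuted by $\Xi$. Lemma \ref{lem:res} therefore gives the linear independence, as well as an isomorphism $\mc A_\psi(\wt G)^{X_\psi}\cong\mc A_\psi(G)$. For quasi-split $\wt G$ only discrete parameters occur \cite[Theorem 2.5.2]{Mok15}.

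Take $S$ large, evaluate Proposition \ref{pro:ttf} on the unit outside $S$, and restrict the twisted characters to $G(F_S)$. This is legitimate because $Z(F_S)G(F_S)$ is open of finite index in $\wt G(F_S)$. Averaging over $a$, we find that the multiplicity of $\pi_S$ in $W_S=(\mc A_\psi(\wt G)^{\wt K^S})^{X_\psi}$ is the stated expression, with the product defining $\<e,\pi\>$ restricted to $S$.

The spaces $W_S$ exhaust $\mc A_\psi(G)$, and the spherical Hecke algebra of $G$ outside $S$ acts on $W_S$ by the character attached to $\psi$. If $\pi$ has the Satake parameters of $\psi$ almost everywhere, then $\tx{Hom}_{G(\A)}(\pi,\mc A_\psi(G))$ is the increasing union of the spaces $\tx{Hom}_{G(F_S)}(\pi_S,W_S)$, and the formula follows. Otherwise both sides vanish.
\end{proof}

\begin{rem}
Suppose that $\psi$ is given by a homomorphism from a global Langlands group. Let $O_\psi$ be the group of those $s\in\GL(R)$ with $s\psi s^{-1}=a\psi$ for a normalized cocycle $a$. It is an extension of $X_\psi$ by $\{\pm1\}^I$, and $O_\psi/\{\pm1\}$ is the group $\mc S_\psi$ attached to the parameter of $G$. The set $\mc P_\psi(a)$ is the fiber over $a$ modulo conjugation by $\{\pm1\}^I$. So the double average is the average over $\mc S_\psi$. The computation in Lemma \ref{lem:sign} below identifies \eqref{eq:sign} with Arthur's character. Theorem \ref{thm:global} is then the formula of \cite{Art89}, with the pairing of \cite[\S4.5]{KalGRI}.
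\end{rem}

\section{Local packets}

Unless stated otherwise, in this section $F$ is $p$-adic, $E$ is a field, and $\wt G=\tx U(V)$.

\subsection{A positivity statement}

For a subgroup $X\subset X_\psi$ let $\mc S_X$ be its preimage in $\mc S^+_\psi$.

\begin{pro} \label{pro:positive}
Assume that the Sylow $2$-subgroup of $X$ is cyclic, and let $\theta$ be a linear character of $\mc S_X$. Then the family
\begin{equation} \label{eq:family}
a\longmapsto\avg_{s\in\mc S_X,\ s\mapsto a}\theta(s)^{-1}\wt\Theta_\psi(s),\qquad a\in X,
\end{equation}
is effective.
\end{pro}

The proof will be completed in \S\ref{sub:proof}. We first reduce to the case where the following condition holds.

\begin{cnd} \label{cnd:core}
Every irreducible constituent $\tau$ of $R$ is either good, or satisfies $\tau\not\cong\tau^*\cong\tau\otimes\chi_a$ for some $a\in X$.
\end{cnd}

\begin{lem}
It suffices to prove Proposition \ref{pro:positive} under Condition \ref{cnd:core}.
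\end{lem}
\begin{proof}
Twisting by $\chi_a$ commutes with $\tau\mapsto\tau^*$ and preserves signs. A constituent violating the condition is either conjugate self-dual of the wrong sign, and so has even multiplicity, or has an $X$-orbit that does not contain $\tau^*$. We can thus write $R=R'\oplus R_0\oplus R'^*$, where $R'$ is totally isotropic and has no good constituent, $R_0$ satisfies the condition, and the classes of $R'$ and $R_0$ are fixed by $X$. Let $S'\subset S_\psi^+$ consist of the elements that preserve this decomposition and lie over $X$. It maps onto $\mc S_X$.

By Lemma \ref{lem:descent} we may assume that the corresponding Levi subgroup $\wt M=\tx{Res}_{E/F}\GL_{n'}\times\tx U(V_0)$ exists in $\wt G$. Let $M=\wt M\cap G$. Choose a rigid cocycle $z_0$ for $\tx{SU}(V_0)\subset M$ that defines the same inner twist of $M$ as $z$. Up to a central coboundary, $z$ and $z_0$ differ by a cocycle with values in a finite central subgroup $Z'\subset M$, which we take to contain the centers of $G$ and $\tx{SU}(V_0)$.

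Let $\Sigma$ be the component group of the preimage of $S'$ in the dual group of $M/Z'$. It maps onto $\mc S_X$, and onto the analogous group $\mc S_{0,X}$ for the parameter $\psi_0$ on $R_0$. (If $R_0=0$, put $\mc S_{0,X}=X$.) The transfer factor of $\wt M$ normalized by $z_0$ is the product of those of its two factors. Lemma \ref{lem:descent} and Lemma \ref{lem:rig}(1), applied to $M$, give a character $\nu$ of $\Sigma$ with
\[ \wt\Theta_\psi(s)=\nu(s)\cdot\tx{Ind}\big(\Theta'_a\otimes\wt\Theta_{\psi_0}(s_0)\big). \]
Here $a$ and $s_0$ are the images of $s\in\Sigma$, and $(\Theta'_a)$ is the effective family of Corollary \ref{cor:gl}. If $\theta\nu^{-1}$ does not factor through $\mc S_{0,X}$, then \eqref{eq:family} vanishes. Otherwise it is induced from the product of $(\Theta'_a)$ with a family \eqref{eq:family} for $\psi_0$.
\end{proof}

\subsection{A finite group of self-twists} \label{sub:finite}

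Assume Condition \ref{cnd:core}. It implies that $\psi$ is bounded. Write $R$ as an orthogonal sum $\bigoplus_{j\in I}R_j$, where each $R_j$ is either irreducible and good, or equal to $\tau\oplus\tau^*$ with $\tau\not\cong\tau^*$ irreducible. Twisting preserves multiplicities. So we can let $X$ act on $I$ in such a way that $R_{aj}\cong R_j\otimes\chi_a^{-1}$, and that the stabilizer $X_j$ of $j$ is the stabilizer of the class of $R_j$. Let $I_0\subset I$ be a set of orbit representatives.

\begin{lem} \label{lem:Oi}
For $i\in I_0$ there is an abelian group $O_i$ of isometries of $R_i$ that is an extension of $X_i$ by $\{\pm1\}$, such that each element above $a$ conjugates $\psi$ to $\chi_a\psi$.
\end{lem}
\begin{proof}
The group of all isometries with this property is an extension of $X_i$ by the centralizer of $\psi$ in $\GL(R_i)$. If $R_i$ is irreducible this centralizer is $\{\pm1\}$. Otherwise it is $\C^\times$, and by Condition \ref{cnd:core} some element of the abelian group $X_i$ acts on it by inversion. Then $H^2(X_i,\C^\times)$ is killed by $2$, so the extension comes from $H^2(X_i,\{\pm1\})$. In both cases we obtain $O_i$. Its commutator is an alternating form on $X_i$ with values in $\{\pm1\}$. This form is trivial because the Sylow $2$-subgroup of $X_i$ is cyclic.
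\end{proof}

This is the only use of the assumption on $X$. For $j=ai$ choose an isometry $u_j:R_i\to R_j$ that intertwines $\psi$ up to $\chi_a$, with $u_i=1$. Let $O$ be the set of $s\in\GL(R)$ for which there is an $a\in X$ with $s\psi s^{-1}=a\psi$, $sR_j=R_{aj}$, and $u_{aj}^{-1}su_j\in O_i$ for all $i\in I_0$ and $j\in Xi$. It is a group, and we have an exact sequence
\[ 1\to\{\pm1\}^I\to O\to X\to1. \]
Since $\{\pm1\}^I$ meets every component of $C_\psi$, the finite group $O^+=\C^\times O\cap\SL(R)$ maps onto $\mc S_X$.

Decompose $R_i$ into weight spaces $R_{i,\xi}$, where $\xi$ runs over the characters of $O_i$ with $\xi(-1)=-1$. The centralizer of $O$ in $\GL(R)$ is
\begin{equation} \label{eq:cent}
\prod_{i\in I_0}\prod_\xi\GL(R_{i,\xi}),
\end{equation}
acting on $R_j$ through $u_j$. Put $L_i=L_{X_i}$. The group $\Gal(L_i/F)$ permutes the weights by the rule of \S\ref{sub:data}, and $\Gal(L_i/E)$ does so simply transitively. Fix a weight $\xi_i$. Let $r_i$ be the reflection fixing it, and put $K_i=L_i^{r_i}$.

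The space $R_{i,\xi_i}$ is a representation over $L_i$ that is good with respect to $L_i/K_i$, and $R_i$ is induced from it. Its endomorphisms are the endomorphisms of $R_i$ that commute with $O_i$. These are scalars, since in the case $R_i=\tau\oplus\tau^*$ some element of $O_i$ exchanges the two summands. Thus $R_{i,\xi_i}=\sigma_i\boxtimes[b_i]$, where $\sigma_i$ is the parameter of a discrete series representation.

\subsection{Globalization}

We begin with a standard consequence of the simple trace formula.

\begin{lem} \label{lem:cusp}
Let $L/K$ be a quadratic extension of number fields and $\delta$ a sign. Let $T$ be a finite set of at least two finite places of $K$, one of them split. Prescribe a conjugate self-dual discrete series representation of $\GL_m$ of sign $\delta$ at each non-split place of $T$, and a supercuspidal representation at each split place of $T$. There is a conjugate self-dual cuspidal representation of $\GL_m(\A_L)$ of sign $\delta$ with these components, up to unramified twists at the split places.
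\end{lem}
\begin{proof}
After twisting by a character we may assume $\delta=(-1)^{m-1}$. Consider a test function $f$ on the quasi-split group $\tx U_{L/K}(m)$ with $f(1)\neq0$. At the non-split places of $T$ we take pseudo-coefficients, and at the split places supercuspidal coefficients restricted to $\{|\det|=1\}$. By \cite[\S7]{Art88} the trace of $f$ on the discrete spectrum is a sum of elliptic semi-simple orbital integrals. After shrinking the support at one more finite place only the identity contributes, so the trace is non-zero.

The split place forces any contributing parameter to be a single cuspidal representation $\sigma$. By \cite[Theorem 2.5.2]{Mok15} its contribution is $\prod_wS\Theta_{\sigma_w}(f_w)$. Choose $\sigma$ for which this is non-zero. At a non-split $w\in T$ the character $S\Theta_{\sigma_w}$ is then not properly induced. So $\sigma_w$ is a discrete parameter, and it must be the prescribed one.
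\end{proof}

Put $L=L_X$. By Krasner's lemma there are a Galois extension of number fields $\dot L/\dot F$ and a place $v_0$ with $\dot F_{v_0}=F$ and $\dot L\otimes\dot F_{v_0}=L$. The two Galois groups are then equal. We obtain subfields $\dot E,\dot L_i,\dot K_i$, and we regard the elements of $X$ as global cocycles. By weak approximation $\mf w$ is the localization of a global Whittaker datum.

Inside the global $L$-group, let $\mc C$ be the intersection of the groups $\mc H(s,a_s)$ for $s\in O$. Its defining equations involve $W_{\dot F}$ only through $\Gal(L/F)$, and $\psi$ provides a solution above each element of that group. Hence $\mc C$ is an extension of $W_{\dot F}$ by \eqref{eq:cent}. As in \S\ref{sub:data}, a local parameter with values in $\mc C$ is given by representations on the spaces $R_{i,\xi_i}$ that are good with respect to $\dot L_i/\dot K_i$.

By Chebotarev's theorem we can choose distinct finite places $u$ and $w_i$, for $i\in I_0$, with the following properties. They differ from $v_0$, are prime to $n!$, and are unramified in $\dot L$. The place $u$ splits completely in $\dot L$, and a Frobenius element at $w_i$ lifts $r_i$. All elements of $X$ have trivial class at these places.

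By Lemma \ref{lem:cusp} we choose for each $i\in I_0$ a cuspidal representation $\dot\sigma_i$ over $\dot L_i$ such that:
\begin{enumerate}
\item $\dot\sigma_i\boxtimes[b_i]$ is good with respect to $\dot L_i/\dot K_i$.
\item The component of $\dot\sigma_i$ above $v_0$ is $\sigma_i$.
\item Above each of the places $u$ and $w_{i'}$, the components of all the $\dot\sigma_i$ are supercuspidal, and no two of them are unramified twists of each other.
\end{enumerate}
The last condition can be met. For an unramified quadratic extension, induction of sufficiently ramified characters in general position along a totally tamely ramified extension gives infinitely many inertial classes of conjugate self-dual supercuspidal representations of either sign.

For $j=ai$ put $\dot\psi_j=(\tx{AI}(\dot\sigma_i)\otimes\chi_a^{-1})\boxtimes[b_i]$, and put $\dot\psi=\boxplus_{j\in I}\dot\psi_j$. The conditions at $u$ show that $\tx{AI}(\dot\sigma_i)$ is cuspidal and that terms from different orbits are distinct. Terms from the same orbit are distinct at $v_0$. All terms are good by \eqref{eq:asai}. So $\dot\psi$ is a discrete parameter, and $X\subset X_{\dot\psi}$. The components of the $\dot\sigma_i$ realize every localization $\dot\psi_w$ as a homomorphism into $\mc C$, with the same restriction to $\SL_2(\C)$ for all $w$ and with $\dot\psi_{v_0}=\psi$. In particular $O^+\subset S^+_{\dot\psi_w}$ for every $w$.

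\begin{lem} \label{lem:model}
Let $O_a$ be the fiber of $O$ over $a\in X$. There is a surjection $s\mapsto e(s)$ from $O_a$ to $\mc P_{\dot\psi}(a)$, with fibers of equal size, such that the localization of $e(s)$ at each $w$ is the pair $(\dot\psi_w,s)$.
\end{lem}
\begin{proof}
Let $d$ be the order of $a$, and let $\dot L_a$ be the field it cuts out. We have $s^{2d}=1$. Consider $R$ as a representation of the preimage of $W_{\dot L_a}$ in $\mc C$. By Mackey's formula it is a sum of twists of representations induced from weight spaces $R_{i,\xi}$ restricted to $\dot L_a\dot L_i$. These are irreducible, because the weight spaces are inequivalent under \eqref{eq:cent}. So every eigenspace $R_\lambda$ of $s$ is a sum of such representations.

Applying base change to $\dot L_a\dot L_i$ and automorphic induction to $\dot L_a$ to conjugates of the $\dot\sigma_i$, we obtain a formal sum $\tau_\lambda$ whose localizations are the representations $R_\lambda\circ\dot\psi_w$. The family $e(s)=(\tau_\lambda)$ is equivariant, is conjugate self-dual, and has transfer $\dot\psi$, because this is so at every place. By Lemma \ref{lem:count} it lies in $\mc P_{\dot\psi}(a)$.

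The group $\{\pm1\}^I$ centralizes $\mc C$, so $e(s)$ is constant on its orbits under conjugation. There are $2^q$ orbits, all of the same size. Indeed, $s$ and $st$ are conjugate exactly when $\prod_{j\in P}t_j=1$ for each orbit $P$ of $a$ on $I$. By Lemma \ref{lem:count} it remains to show that $e(s)$ determines the orbit of $s$.

Let $P\subset Xi$ have size $k$. Since $O_i$ is abelian, $s^k$ acts on $\bigoplus_{j\in P}u_jR_{i,\xi_i}$ by a scalar $\beta_P(s)$, and $\beta_P(st)=\beta_P(s)\prod_{j\in P}t_j$. At a fixed place above $u$, this subspace is the isotypic component in $\bigoplus_{j\in P}R_j$ of one of the prescribed supercuspidal parameters. Therefore $\beta_P(s)=\lambda^k$ for any $\lambda$ such that the summand of $\tau_\lambda$ above $P$ contains that parameter. So $e(s)$ determines every $\beta_P(s)$.
\end{proof}

\begin{lem} \label{lem:sign}
The function $\epsilon_{\dot\psi}(s):=\epsilon_{\dot\psi}(e(s))$ is a quadratic character of $O/\{\pm1\}$.
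\end{lem}
\begin{proof}
Let $\mc C_1$ be the centralizer of $\SL_2(\C)$ in $\mc C$. The space $\wh{\mf g}_1$ is a symplectic representation of $\mc C_1\times O$. Write it as $\bigoplus W_\alpha\otimes\rho_\alpha$, where the $W_\alpha$ are distinct irreducible representations of $\mc C_1$. Put $\varepsilon(W)=\prod_w\varepsilon(\frac12,W\circ\dot\psi_w)$. The local determinants of $W$ form a Hecke character, built from the central characters of the $\dot\sigma_i$. Hence $\varepsilon(W)\varepsilon(W^\vee)=1$. Now
\[ \epsilon_{\dot\psi}(s)=\prod_\alpha\varepsilon(W_\alpha)^{\dim\rho_\alpha^{s=-1}}. \]
The factors with $W_\alpha$ not self-dual cancel in pairs. If $W_\alpha$ is orthogonal, then $\rho_\alpha$ is symplectic and the exponent is even. If $W_\alpha$ is symplectic, then $\rho_\alpha$ is orthogonal and the factor is $1$ or $\det\rho_\alpha(s)$, according to the sign of $\varepsilon(W_\alpha)$.
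\end{proof}

\subsection{Proof of Proposition \ref{pro:positive}} \label{sub:proof}

We may compute the averages \eqref{eq:family} over $O^+$. They vanish unless $\theta|_{\mu_n}=\zeta$, so assume this. With $k$ as in Lemma \ref{lem:rig} we can write
\[ \theta(yt)=y^k\epsilon(t),\qquad t\in\{\pm1\}^I,\quad yt\in\SL(R). \]
Here $\epsilon$ is an $X$-invariant character with $\epsilon(-1)=\tx{sgn}(V)$. By Lemma \ref{lem:rig} we may replace $z$ by any other rigidification of the same inner twist, provided that we multiply $\theta$ by the resulting character. This leaves $\epsilon$ unchanged.

For $i\in I_0$ put $\epsilon_i(t)=\prod_{j\in Xi}t_j$. By Lemma \ref{lem:sign} the character $\epsilon\,\epsilon_{\dot\psi}$ of $\{\pm1\}^I$ is $X$-invariant. So it equals $\prod_{i\in J}\epsilon_i$ for a subset $J\subset I_0$.

By the choice of $w_i$, there is a place of $\dot K_i$ above it that is inert in $\dot L_i$. The component of $\dot\sigma_i\boxtimes[b_i]$ at that place is a good irreducible constituent of $\dot\psi_{w_i}$. It occurs once in $R_j$ for $j\in Xi$, and in no other $R_j$. Let $\eta_i$ be the determinant of the corresponding orthogonal factor of $C_{\dot\psi_{w_i}}$. Its restriction to $\{\pm1\}^I$ is $\epsilon_i$.

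We have $\tx{sgn}(V)\prod_{i\in J}\eta_i(-1)=1$. So there is a Hermitian space $\dot V$ over $\dot E$ that equals $V$ at $v_0$, has sign $\eta_i(-1)$ at $w_i$ for $i\in J$, and gives the trivial pure inner twist at all other places. Choose a global rigidification of $\tx{SU}(\dot V)$ \cite{KalGRI}, and take for $z$ its localization at $v_0$.

Fix a large finite set $S$ of places. For each $w\in S\smallsetminus\{v_0\}$ we define a group $G'_w$ on which all $\omega_a$ with $a\in X$ are trivial, a function $\ell_w:\tx{Irr}(G'_w)\to\{0,1\}$, and a linear character $\kappa_w$ of $O^+$, such that
\[ \ell_w\big(\wt\Theta_{\dot\psi_w}(s)|_{G'_w}\big)=\kappa_w(s),\qquad s\in O^+. \]
\begin{enumerate}
\item Let $w=w_i$ with $i\in J$. Take $G'_w=\tx U(\dot V_w)$. The parameter $\dot\psi_w$ is bounded and trivial on the copy of $\SL_2(\C)$ inside the local Langlands group, so Fact \ref{fct:unitary} applies. Let $\ell_w$ be the indicator function of $\wt\pi_{\eta_i}$. We have $O^+\subset N_{\dot\psi_w}$, and by Lemma \ref{lem:rig}(2) we can take for $\kappa_w$ the restriction of the character $yt\mapsto y^{k_w}\eta_i(t)$ of that group.
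\item At all other places take $G'_w=\tx{SU}(\dot V_w)$. The local rigid twist is equivalent to a central cocycle. Let $\ell_w$ be given by Lemma \ref{lem:generic}, and $\kappa_w$ by Lemma \ref{lem:rig}(1).
\end{enumerate}

Let $\mc A$ be the space of $\wt K^S$-invariants in $\mc A_{\dot\psi}(\tx U(\dot V))$. Put $G'=\prod G'_w$ and $\ell=\prod\ell_w$, and define
\[ W=\bigoplus_{\ell(\pi')=1}\tx{Hom}_{G'}(\pi',\mc A). \]
This is a representation of $\wt G(F)$ of finite length. Multiplication by the automorphic characters $\omega_a$ commutes with $G'$, and so defines multiplicative operators $A_a$ on $W$. Put $\kappa=\epsilon_{\dot\psi}\prod_w\kappa_w$, a character of $O^+$. By Proposition \ref{pro:ttf} and Lemma \ref{lem:model},
\[ \tx{tr}(fA_a\mid W)=\avg_{s\in O^+,\ s\mapsto a}\kappa(s)\wt\Theta_\psi(s)(f). \]

It remains to compare $\kappa$ with $\theta^{-1}$. Let $t\in\{\pm1\}^I$ and $yt\in\SL(R)$. At each place take the ratio of the transfer factor for $ys_\psi t$ normalized by the rigid twist to the factor for $s_\psi t$ normalized by $\dot V$. Both normalizations satisfy the product formula, so the product of these ratios is $1$. The ratio is $y^k$ at $v_0$. It is $\kappa_w(yt)\epsilon_i(t)$ at $w=w_i$ for $i\in J$, it is $\kappa_w(yt)$ at the other places of $S$, and it is $1$ outside $S$. Therefore
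\[ \kappa(yt)=y^{-k}\epsilon_{\dot\psi}(t)\prod_{i\in J}\epsilon_i(t)=y^{-k}\epsilon(t)=\theta(yt)^{-1}. \]
So $\kappa\theta$ factors through $X$, and \eqref{eq:family} is the product of an effective family with a character of $X$. \qed

\subsection{Arthur packets and tempered packets}

Let $\Pi_\psi(G)$ be the set of $\pi$ with $\<1,\pi\>\neq0$. Since $\wt\Theta_\psi(1)$ is the character of the Arthur packet of $\wt G$, this set consists of the constituents of the restriction of that packet.

\begin{thm} \label{thm:local}
Let $E/F$ be a quadratic extension of $p$-adic fields, $(G,z)$ a rigid inner twist of $G^*$, and $\psi$ a parameter.
\begin{enumerate}
\item If $X\subset X_\psi$ has cyclic Sylow $2$-subgroup, then each $\<-,\pi\>$ restricts to the character of a representation of $\mc S_X$. The function $\<-,\pi\>$ vanishes on $\mc S_\psi^+$ unless $\pi\in\Pi_\psi(G)$.
\end{enumerate}
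Assume now that $p$ is odd, or that $n$ is odd, or more generally that $X_\psi$ has cyclic Sylow $2$-subgroup.
\begin{enumerate}
\setcounter{enumi}{1}
\item Each $\<-,\pi\>$ is the character of a representation of $\mc S^+_\psi$ on which $\mu_n$ acts by $\zeta$.
\item If $\psi$ is tempered, then $\pi\mapsto\<-,\pi\>$ is a bijection from $\Pi_\psi(G)$ to the set $\tx{Irr}(\mc S_\psi^+,\zeta)$ of irreducible characters lying over $\zeta$. For $z=1$ the trivial character corresponds to the unique $\mf w$-generic member.
\end{enumerate}
For all $p$ and $n$, the sets $\Pi_\psi(G)$ attached to the $\Xi$-orbits of tempered parameters partition the tempered dual of $G(F)$.
\end{thm}
\begin{proof}
For an irreducible character $\rho$ of $\mc S_X$ put $\Theta_\rho=\avg_{s\in\mc S_X}\overline{\rho(s)}\,\Theta_\psi(s)$. Then $\Theta_\psi(s)=\sum_\rho\rho(s)\Theta_\rho$ on $\mc S_X$. We must show that $\Theta_\rho$ is the character of a representation of $G(F)$.

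The group $\mc N=\pi_0(N_\psi)$ is abelian and normal, with abelian quotient. By Clifford theory $\rho$ is induced from the stabilizer of a character of $\mc N$. Modulo the kernel of that character, the stabilizer is a central extension of an abelian group. It follows that $\rho$ is induced from a linear character $\theta$ of $\mc S_{X'}$ for some $X'\subset X$. By Frobenius reciprocity, $\Theta_\rho$ is the restriction to $G(F)$ of the average over $X'$ of the family \eqref{eq:family}. By Proposition \ref{pro:positive} this is the character of $W^{X'}$. Every $s$ lies in some $\mc S_X$ with $X$ cyclic, so $|\<s,\pi\>|\leq\<1,\pi\>$. This proves the first point.

If $p$ is odd, $D(F)$ is the product of a cyclic group and a pro-$p$ group. If $n$ is odd, $X_\psi$ has odd order. In both cases the Sylow $2$-subgroup of $X_\psi$ is cyclic. Taking $X=X_\psi$ gives the second point.

Let $\psi$ be tempered, and let $(-,-)$ be the Hermitian form for which the irreducible characters of $G(F)$ are orthonormal. We compute $g(s)=(\Theta_\psi(s),\Theta_\psi(1))$. If $s\notin\mc N$, then $\wt G(F)$ acts on the two arguments by different characters, so $g(s)=0$. For irreducible representations of $\wt G(F)$ we have
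\begin{equation} \label{eq:clifford}
\dim\tx{Hom}_{G(F)}(\wt\pi,\wt\pi')=\#\{a\in\Xi\mid\wt\pi\otimes\omega_a\cong\wt\pi'\}.
\end{equation}
The twist of a member of the packet lies in the packet exactly when $a\in X_\psi$. So Fact \ref{fct:unitary} and Lemma \ref{lem:rig} give $g(yt)=|X_\psi|\sum_\epsilon y^k\epsilon(t)$. The functions $yt\mapsto y^k\epsilon(t)$ in this sum are exactly the characters of $\mc N$ lying over $\zeta$. Hence $g$ is the character induced from their sum, that is, $g=\sum_\rho\rho(1)\rho$ with $\rho$ running over $\tx{Irr}(\mc S^+_\psi,\zeta)$. Taking the coefficient of $\rho$ gives
\[ \sum_{\rho'}\rho'(1)\,(\Theta_\rho,\Theta_{\rho'})=\rho(1). \]
All the inner products are non-negative integers. The equation shows that $\Theta_\rho\neq0$, so the term $\rho'=\rho$ is already at least $\rho(1)$. Therefore the $\Theta_\rho$ are distinct irreducible characters, which gives the bijection. For $z=1$, the identity $\tx{Wh}(\Theta_\psi(s))=1$ shows that $\Theta_\rho$ is $\mf w$-generic exactly when $\rho$ is trivial.

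Every tempered representation of $G(F)$ occurs in the restriction of a tempered representation of $\wt G(F)$. So the last assertion follows from Fact \ref{fct:unitary} and \eqref{eq:clifford}.
\end{proof}

\begin{cor}
Let $V$ be a Hermitian space over a number field and $G=\tx{SU}(V)$. Assume that $n$ is odd or that all places above $2$ split in $E$. Then all local pairings in Theorem \ref{thm:global} are characters of representations of the groups $\mc S^+_{\psi_v}$.
\end{cor}
\begin{proof}
At non-split finite places this is Theorem \ref{thm:local}. At split places it follows from Corollary \ref{cor:gl} and Lemma \ref{lem:rig}(1). At a non-split real place $X_{\psi_v}$ is trivial, and Lemmas \ref{lem:descent} and \ref{lem:rig}(2) reduce the claim to the same statement for real unitary groups, which is proved in \cite{MR19}.
\end{proof}

\section{Two examples}

\subsection{Large multiplicities}

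Multiplicities for quasi-split unitary groups are at most one when the parameter is generic. For special unitary groups the non-abelian component groups make them unbounded.

\begin{exa}
Let $F=\Q$, $E=\Q(i)$, and let $G$ be the quasi-split $\tx{SU}(3)$. Choose $k\geq1$ primes congruent to $11$ modulo $12$, and a cubic ring class character $\chi$ whose conductor is their product. Put $\psi=1\boxplus\chi\boxplus\chi^2$. At each of the $k$ primes, $\mc S^+_{\psi_v}/\mu_3$ is the alternating group $A_4$. Let $\pi_v$ correspond to its three-dimensional character at these primes, and let $\pi_v$ be the generic member at all other places. That character vanishes on the elements of order $3$, so only $a=1$ contributes in Theorem \ref{thm:global}. We find
\[ m_\psi(\pi)=\frac{3^k+3(-1)^k}{12}. \]
\end{exa}

\subsection{Failure of the Hasse principle for related elements} \label{sub:hasse}

Let $F=\Q$, $K_+=\Q(\sqrt{13})$, $K_-=\Q(\sqrt{17})$, $E=\Q(\sqrt{221})$, and $L=K_+K_-$. Every place of $\Q$ splits in one of the three quadratic fields. Choose $c$ to fix $K_+$, let $a$ be the quadratic character of $K_+$, and let $s=\tx{diag}(1,i,-1,-i)$. Then $\mc H(s,a)$ is elliptic. Its group $\wt H$ is the product of the Weil restrictions of the norm one tori of $L/K_+$ and $L/K_-$.

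\begin{pro}
Let $V$ be the diagonal Hermitian space $\<1,5,13,17\>$ over $E$, and $G=\tx{SU}(V)$. There are related strongly regular elements in $H(\Q_v)\times G(\Q_v)$ for every $v$, but not in $H(\Q)\times G(\Q)$.
\end{pro}
\begin{proof}
Since $H$ is a torus, related elements exist over a field exactly when $\wt H$ embeds admissibly in $\tx U(V)$ over that field. This means that $V$ is the orthogonal sum of the traces of Hermitian lines $\<x_\pm\>$ for $L/K_\pm$. Such a sum has determinant $13N(x_+)\cdot17N(x_-)$.

If $v$ splits in $E$ there is no condition. Otherwise $v$ is finite and splits in $K_+$ or $K_-$, so both determinant classes occur. This proves local existence.

A global embedding would make $5$ a product of norms from $K_+$, $K_-$, and $E$. Consider the character $\varphi(x)=\prod_v(x,17)_v$ of $\Q^\times$, where $v$ runs over the places split in $K_+$. At these places $(x,17)_v=(x,221)_v$, so $\varphi$ kills the norms from $K_-$ and from $E$. By reciprocity $\varphi(x)$ is also the product over the remaining places. There $(x,17)_v$ is either trivial or equal to $(x,13)_v$, so $\varphi$ also kills the norms from $K_+$. But $(5,17)_v=-1$ exactly for $v=5$ and $v=17$, and of these only $17$ splits in $K_+$. Thus $\varphi(5)=-1$.
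\end{proof}

The character $\varphi$ is classical, and obstructions of this kind to embedding algebras with involution were found by Prasad and Rapinchuk \cite{PR10}. The observation made here is that the torus is an elliptic endoscopic group. This datum occurs in Proposition \ref{pro:ttf} for every discrete parameter transferred from $\wt H$.

\begin{thebibliography}{AGIKMS}
\small

\bibitem[AC89]{AC89} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[Art88]{Art88} J. Arthur, \emph{The invariant trace formula II}, J. Amer. Math. Soc. 1 (1988).

\bibitem[Art89]{Art89} J. Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989).

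\bibitem[Art96]{Art96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[Bad08]{Bad08} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, AMS, 2000.

\bibitem[FKS]{FKS} J. Fintzen, T. Kaletha, and L. Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).

\bibitem[FL25]{FL25} M. Fatou and B. Lemaire, \emph{Induction automorphe: repr\'esentations unitaires et spectre r\'esiduel}, arXiv:2505.02775.

\bibitem[GGP]{GGP} W. T. Gan, B. Gross, and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

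\bibitem[HD26]{HD26} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Hen12]{Hen12} G. Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France 140 (2012).

\bibitem[HH95]{HH95} G. Henniart and R. Herb, \emph{Automorphic induction for $\GL(n)$ (over local non-Archimedean fields)}, Duke Math. J. 78 (1995).

\bibitem[HS12]{HS12} K. Hiraga and H. Saito, \emph{On $L$-packets for inner forms of $\SL_n$}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[Kal16]{KalRI} T. Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. 184 (2016).

\bibitem[Kal18a]{KalGRI} T. Kaletha, \emph{Global rigid inner forms and multiplicities of discrete automorphic representations}, Invent. Math. 213 (2018).

\bibitem[Kal18b]{KalRIBG} T. Kaletha, \emph{Rigid inner forms vs isocrystals}, J. Eur. Math. Soc. 20 (2018).

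\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

\bibitem[KS99]{KS99} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

\bibitem[KT]{KT} T. Kaletha and O. Ta\"ibi, \emph{Global rigid inner forms vs isocrystals}, arXiv, December 2018.

\bibitem[Lab85]{Lab85} J.-P. Labesse, \emph{Cohomologie, $L$-groupes et fonctorialit\'e}, Compositio Math. 55 (1985).

\bibitem[LL79]{LL79} J.-P. Labesse and R. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).

\bibitem[LLS]{LLS} B. Liu, C.-H. Lo, and F. Shahidi, \emph{On anti-tempered local Arthur packets and a lemma of Arthur}, arXiv:2405.17407.

\bibitem[LMW]{LMW} B. Lemaire, C. M\oe glin, and J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

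\bibitem[Mok15]{Mok15} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[MR19]{MR19} C. M\oe glin and D. Renard, \emph{Sur les paquets d'Arthur des groupes unitaires et quelques cons\'equences pour les groupes classiques non quasi-d\'eploy\'es}, Pacific J. Math. 299 (2019).

\bibitem[MW16]{MW16} C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.

\bibitem[PR10]{PR10} G. Prasad and A. Rapinchuk, \emph{Local-global principles for embedding of fields with involution into simple algebras with involution}, Comment. Math. Helv. 85 (2010).

\bibitem[Sha81]{Sha81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[She08]{She08} D. Shelstad, \emph{Tempered endoscopy for real groups III}, Represent. Theory 12 (2008).

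\bibitem[Ta\"i19]{Tai19} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Var17]{Var17} S. Varma, \emph{On descent and the generic packet conjecture}, Forum Math. 29 (2017).

\bibitem[Xu16]{Xu16} B. Xu, \emph{On a lifting problem of $L$-packets}, Compositio Math. 152 (2016).

\bibitem[Xu18]{Xu18} B. Xu, \emph{$L$-packets of quasisplit $\tx{GSp}(2n)$ and $\tx{GO}(2n)$}, Math. Ann. 370 (2018).

\end{thebibliography}

\end{document}
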